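\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Complex powers of the characteristic polynomial]{The characteristic polynomial of a random unitary matrix and complex Gaussian multiplicative chaos -- The phase diagram}
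\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complex powers of the absolute value, and of the exponential of the argument, of the characteristic polynomial of a Haar distributed unitary matrix, and more generally of any circular $\beta$-ensemble. We prove that there are three phases. In the first, the powers converge to a complex Gaussian multiplicative chaos, also outside the $L^2$-region. In another, they converge to a white noise whose intensity is a real chaos measure. In the remaining glassy phase we compute the free energy, which gives the limiting distribution of the zeros of the partition function. The proofs rest on an exact description of the Fourier spectrum in terms of a Markov chain.
\end{abstract}

\maketitle

\section{Introduction}

The characteristic polynomial $p_n$ of the Circular Unitary Ensemble (CUE) is the standard model for the Riemann $\zeta$-function on the critical line \cite{ks}. Its logarithm converges to a log-correlated Gaussian field \cite{ds,hko}. Fyodorov and Keating \cite{fk} proposed to study it through the partition function $\int|p_n|^\alpha$, and Webb \cite{webb} proved that for small real $\alpha$ and $\beta$, the function $|p_n|^\alpha e^{\beta\Im\log p_n}$, divided by its mean, converges to a Gaussian multiplicative chaos (GMC) measure.

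\vspace{0.3cm}

Much is now known for real exponents. Nikula, Saksman and Webb \cite{nsw} reached the critical point for the CUE from below. Chhaibi and Najnudel \cite{cn} and Lambert and Najnudel \cite{ln} connected GMC with all circular $\beta$-ensembles. The law of the maximum was found in \cite{cmn,pz,lnpz}, and recent moment asymptotics are in \cite{an,cmnn}.

\vspace{0.3cm}

Complex exponents lead to different phenomena, because the size of the partition function is then decided by cancellation. Derrida \cite{derrida} found three phases in the random energy model at complex temperature; see \cite{kk} for proofs. The same diagram appears for cascades \cite{des,bjm} and for log-correlated Gaussian fields \cite{lrv,lacoin1,lacoin3}. Webb asked in \cite[Section 5.1]{webb} what happens for $p_n$ when $\alpha$ and $\beta$ are complex. As far as we know, limit theorems have been available only for special exponents. Junnila, Saksman and Webb \cite{jsw} treated some purely imaginary ones in the $L^2$-region of the CUE, and Najnudel, Paquette and Simm \cite{nps} studied the holomorphic case.

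\vspace{0.3cm}

There are reasons to doubt that the Gaussian diagram applies. The polynomial has $n$ zeros on the circle. Its argument is essentially lattice valued, so that correlation functions contain oscillating Fisher--Hartwig terms which can be much larger than the Gaussian one. Moreover, in two of the three phases the leading contribution comes from the scale of the eigenvalue spacing, where nothing is Gaussian.

\vspace{0.3cm}

We show that the diagram nevertheless holds, for two independent complex exponents and for every Dyson index, apart from an explicit exceptional set of exponents. We obtain the limiting random generalized function in the chaos phase, in the white noise phase, and on the boundary between them. We obtain the free energy in all three phases. We do not identify a limit law in the glassy phase or on its boundary.

\vspace{0.3cm}

We use the martingales built from Verblunsky coefficients, as in \cite{cmn,cn,ln}. The new tool is an exact formula: the mean squares of the Fourier coefficients of any complex power of $p_n$ are proportional to the law of the area under the path of a Markov chain on $\Z$. This turns cancellation into a statement about positive quantities. The formula is related in spirit to the link with the Ewens measure in \cite{nps}, and to the equations for the Fourier modes of the Pr\"ufer phase in \cite{qv}. The use of $L^p$-bounds and analyticity for complex martingales goes back to Biggins \cite{biggins}. Gaussian limits with a chaos variance occur in \cite{lrv,lacoin3,nps,gv}.

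\vspace{0.3cm}

Section 2 contains the definitions, the results and the plan of the proof. In Section 3 we introduce the chain and prove our variance estimates. The main results are proved in Section 4, and Section 5 lists open problems. An appendix constructs the limiting objects.

\section{The circular ensembles, the main results, and the strategy of the proof}

Fix $\nu>0$, and let $(\theta_1,\dots,\theta_n)$ have density proportional to $\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^{2/\nu}$. The Dyson index is thus $2/\nu$, and the CUE is the case $\nu=1$. We write $z=e^{i\theta}$, we let $\int$ denote integration against $d\theta/2\pi$, and we put $\widehat h(l)=\int hz^{-l}$. Let
\[
\log p_n(\theta)=\sum_{j=1}^n\log(1-ze^{i\theta_j}),
\]
with the principal branch in each term. This is the convention of \cite{webb} with $\theta$ replaced by $-\theta$.

\begin{definition}
For $\alpha,\beta\in\C$ put $a=\frac12(\alpha-i\beta)$, $b=\frac12(\alpha+i\beta)$, and
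\[
f_n=|p_n|^\alpha e^{\beta\Im\log p_n}=e^{a\log p_n+b\overline{\log p_n}}.
\]
Define $s,t\ge0$ by
\[
s^2=\nu\big((\Re\alpha)^2+(\Re\beta)^2\big),\qquad t^2=\nu\big((\Im\alpha)^2+(\Im\beta)^2\big).
\]
The three phases are the following open subsets of $\C^2$:
\begin{align*}
\mathrm{I}&=\{s\le1,\ s^2+t^2<2\}\cup\{s\ge1,\ s+t<2\},\\
\mathrm{II}&=\{s>1,\ s+t>2\},\qquad \mathrm{III}=\{s<1,\ s^2+t^2>2\}.
\end{align*}
Let $\Lambda(s)=\frac12(s^2-1)$ for $s\le1$ and $\Lambda(s)=s-1$ for $s\ge1$. Let $\Upsilon(s,t)=\frac14(s^2-t^2)$ in phase $\mathrm I$ and $\Upsilon(s,t)=\Lambda(s)$ elsewhere.
\end{definition}

Note that $\Re(\nu ab)=\frac14(s^2-t^2)$. For $s<2$, phase I is the set where this number exceeds $\Lambda(s)$, so that $\Upsilon$ is the larger of the two. Phase I is convex.

We recall how to put all $p_n$ on one probability space. Let $\gamma_0,\gamma_1,\dots$ and $\eta$ be independent and rotation invariant, with $|\eta|=1$ and
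\[
\mathbb P(|\gamma_m|^2>x)=(1-x)^{N_m},\qquad N_m=(m+1)/\nu.
\]
Let $\F_k=\sigma(\gamma_0,\dots,\gamma_{k-1})$ and $M_\gamma(Q)=(Q-\bar\gamma)/(1-\gamma Q)$. For $|z|\le1$ define
\[
Q_0=z,\qquad Q_{m+1}=zM_{\gamma_m}(Q_m),\qquad L_k=\sum_{m<k}\log(1-\gamma_mQ_m).
\]
Here $e^{L_k}$ is the reversed orthogonal polynomial $\Phi_k^*$, and $|Q_m|=1$ on the circle.

\begin{theorem}[Killip and Nenciu \cite{kn}, see also \cite{cmn}; Chhaibi and Najnudel \cite{cn}]\label{th:known}
The function $\log p_{n+1}$ has the law of $L_n+\log(1-\eta Q_n)$. Almost surely, $L_n$ converges locally uniformly in the open disc to
\[
G(z)=\sqrt\nu\sum_{k\ge1}\frac{Z_k}{\sqrt k}z^k,
\]
where the $Z_k$ are independent standard complex Gaussians.
\end{theorem}

We always use this coupling. For $(\alpha,\beta)$ in phase I, the appendix constructs the complex chaos
\[
\mu_{\alpha,\beta}=e^{\alpha\Re G+\beta\Im G}\big/\E e^{\alpha\Re G+\beta\Im G}
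\]
as an element of the Sobolev space $\cH^{-2}$. For real exponents it is the usual GMC measure. Put $\alpha_*=\frac12\min(1,1/\nu)$. For the CUE, the condition $\Re\alpha>-\alpha_*$ below is the condition $\alpha>-\frac12$ of \cite{webb}.

\begin{theorem}\label{th:main}
Let $\nu>0$ and $\Re\alpha>-\alpha_*$.

\emph{(i)} If $(\alpha,\beta)$ is in phase $\mathrm I$ and $a,b\notin\{-1,-2,\dots\}$, then
\[
\E\left\|\frac{f_n}{\E f_n(0)}-\mu_{\alpha,\beta}\right\|_{\cH^{-2}}\to0 .
\]

\emph{(ii)} Suppose $s<1$, $s^2+t^2\ge2$ and $a,b\notin\{0,-1,-2,\dots\}$. Let $V_n=\E|\int f_n|^2$. There is a constant $c>0$ such that $V_n\sim cn^{s^2-1}$ if $s^2+t^2>2$, and $V_n\sim cn^{s^2-1}\log n$ if $s^2+t^2=2$. Moreover, $f_n/\sqrt{V_n}$ converges in law in $\cH^{-2}$, jointly with $G$, to a random generalized function $\mathcal W$. Given $G$, it is a circularly symmetric complex Gaussian white noise with
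\[
\E\big(|\mathcal W(g)|^2\,\big|\,G\big)=\mu_{2\Re\alpha,2\Re\beta}(|g|^2).
\]
\end{theorem}

\begin{remark}
The excluded exponents are truly exceptional. If $b=0$, then $f_n=p_n^a$ is holomorphic and its Fourier coefficients converge without normalization. If $b$ is a negative integer, then $f_n$ is a multiple of $z^{n|b|}p_n^{a+b}$, because $p_n/\bar p_n$ is a multiple of $z^n$. So $\widehat{f_n}(l)=0$ for $l<n$. The case of $a$ is symmetric.
\end{remark}

To describe the free energy, fix $\phi\in[-\frac\pi2,\frac\pi2]$ and $y\in\R$, and consider the complex half-plane of exponents
\begin{equation}\label{eq:leaf}
(\alpha,\beta)=w(\cos\phi,\sin\phi)+iy(-\sin\phi,\cos\phi),\qquad\Re w>0.
\end{equation}
On it $s=\sqrt\nu\Re w$ and $t^2=\nu((\Im w)^2+y^2)$. These half-planes cover all exponents with $\Re\alpha\ge0$ and $s>0$. Write $\mathcal Z_n(w)=\int f_n$.

\begin{theorem}\label{th:free}
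For every $\nu$, $\phi$ and $y$,
\[
\frac{\log|\mathcal Z_n(w)|}{\log n}\to\Upsilon(s,t)\qquad\text{in probability in }L^1_{\rm loc}(\{\Re w>0\}).
\]
\end{theorem}

Taking Laplacians gives the distribution of the zeros. We state the most classical case.

\begin{corollary}
For the CUE, the counting measure of the zeros of $w\mapsto\int|p_n|^w$ in $\{\Re w>0\}$, divided by $\log n$, converges vaguely in probability. The limit is the sum of three measures: $\frac1{2\pi}$ times area on $\{\Re w<1,\ |w|>\sqrt2\}$; $\frac1{2\sqrt2\pi}$ times length on $\{\Re w<1,\ |w|=\sqrt2\}$; and $\frac{|\Im w|}{2\sqrt2\pi}$ times length on $\{\Re w>1,\ \Re w+|\Im w|=2\}$.
\end{corollary}

\textbf{Strategy of proof:} On the circle put $F_k=e^{aL_k+b\bar L_k}$. Then
\begin{equation}\label{eq:last}
f_{n+1}=F_n\sum_{j\in\Z}B_j\eta^jQ_n^j,
\end{equation}
where the $B_j$ are the Fourier coefficients of $(1-z)^a(1-\bar z)^b$. We expand $F_nQ_n^j$ as a sum of orthogonal terms, indexed by the paths of a Markov chain. The frequency of a term is the area under its path. Moving one jump of the path spreads out this area, and Parseval's identity then gives square root cancellation. Interpolation turns this into $L^p$-estimates that cover phase I. In phase III the expansion reduces to multilinear forms, to which the fourth moment theorem applies. The free energy in phase II then follows from the other two phases and subharmonicity.

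\section{Variance estimates and a Markov chain}

Constants in this section are locally uniform in $(\alpha,\beta)$. For fixed $\theta$, the variables $\gamma_mQ_m$ are independent and distributed as the $\gamma_m$. Gauss's summation formula gives, with $N=N_m$ and for $\Re(a+b)>-1-N$,
\begin{equation}\label{eq:gauss}
\E(1-\gamma_m)^a(1-\bar\gamma_m)^b=\frac{\Gamma(1+N)\Gamma(1+N+a+b)}{\Gamma(1+N+a)\Gamma(1+N+b)}=1+\frac{\nu ab}m+O(m^{-2}).
\end{equation}
The value $N=0$ gives $B_0$. Put $\lambda=a+\bar b$, so that $|F_k|=|e^{\lambda L_k}|$, $\Re\lambda=\Re\alpha$ and $\nu|\lambda|^2=s^2$. Then
\begin{equation}\label{eq:onepoint}
\E|F_k|^p\sim Ck^{p^2s^2/4}\qquad\text{if }p\Re\alpha>-1-1/\nu .
\end{equation}
This condition holds whenever $ps<2$, since $2/\sqrt\nu\le1+1/\nu$. In the same way, if $s<2$ and $s+t\le2$, then $\E F_k\sim Ck^{\nu ab}$ and $\E F_k\neq0$.

We shall prove two estimates. The first puts no restriction on $\Re\alpha$.

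\begin{proposition}\label{prop:block}
There is $k_0$ such that for $k_0\le k\le n\le2k$, $1\le p\le2$ and $ps<2$,
\[
\Big\|\int g\,\big(F_n-\E(F_n|\F_k)\big)\Big\|_{L^p(\mathbb P)}\le C\|g\|_\infty\,k^{\frac1p-1+\frac{ps^2}4}.
\]
\end{proposition}

For $s<2$, the infimum of the exponent over the admissible $p$ is $\Lambda(s)$.

\begin{proposition}\label{prop:last}
Let $\Re\alpha>-\alpha_*$ and $\Delta_n=f_{n+1}-B_0F_n$. Then
\begin{equation}\label{eq:lastL2}
\E|\widehat{\Delta_n}(l)|^2\le C(1+|l|)\,n^{s^2-1}.
\end{equation}
If $s<2$, then $\E|\widehat{\Delta_n}(l)|\le C_\epsilon(1+|l|)^{1/2}n^{\Lambda(s)+\epsilon}$ for every $\epsilon>0$.
\end{proposition}

\subsection{The path expansion}
For $|\gamma|<1=|Q|$ define $A_{j,j'}(\gamma)$ by
\[
U_{j,\gamma}(Q):=(1-\gamma Q)^a(1-\overline{\gamma Q})^bM_\gamma(Q)^j=\sum_{j'\in\Z}A_{j,j'}(\gamma)Q^{j'}.
\]
Then
\begin{gather}
F_{m+1}Q_{m+1}^j=z^jF_m\sum_{j'}A_{j,j'}(\gamma_m)Q_m^{j'},\label{eq:rec}\\
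A_{j,j'}(e^{i\phi}\gamma)=e^{i(j'-j)\phi}A_{j,j'}(\gamma).\label{eq:rot}
\end{gather}
The modulus of $U_{j,\gamma}$ does not depend on $j$. By Parseval's identity,
\[
\sum_{j'}\E|A_{j,j'}(\gamma_m)|^2=\E|(1-\gamma_m)^\lambda|^2=:d_m\qquad\text{for every }j.
\]
So $\pi_m(j,j')=\E|A_{j,j'}(\gamma_m)|^2/d_m$ is a Markov kernel. It is defined for all large $m$, and for all $m$ if $\Re\alpha>-\alpha_*$.

Let $\bP_{n,j}$ be the law of the chain $J_n=j,J_{n-1},J_{n-2},\dots$, in which \emph{step $m$} leads from $J_{m+1}$ to $J_m$ and has kernel $\pi_m$. Time thus runs downwards, and the \emph{first} jump is the one at the largest step. Put
\[
D_{k,n}=\prod_{k\le m<n}d_m,\qquad D_n=D_{0,n}=\E|F_n|^2,\qquad S_{k,n}=\sum_{k<m\le n}J_m,\qquad S=\sum_{0\le m\le n}J_m .
\]
A path $\omega=(J_n,\dots,J_k)$ has the amplitude $\cA(\omega)=\prod_{k\le m<n}A_{J_{m+1},J_m}(\gamma_m)$. For a set $\cB$ of paths from $j$ and an $\F_k$-measurable function $h$, let
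\begin{align*}
T_j(\cB,h)&=\sum_{\omega\in\cB}\cA(\omega)\int hQ_k^{J_k}z^{S_{k,n}},\\
[\cB]&=\sum_{j'}\sup_l\bP_{n,j}(\cB,\ S_{k,n}=l,\ J_k=j').
\end{align*}
By \eqref{eq:rec}, if $\cB$ consists of all paths then $T_j(\cB,gF_k)=\int gF_nQ_n^j$. By \eqref{eq:rot}, paths with different increments have orthogonal amplitudes. Together with Parseval's identity and $|Q_k|=1$, this proves the following.

\begin{lemma}\label{le:exact}
We have
\begin{align*}
\E\big(|T_j(\cB,h)|^2\,\big|\,\F_k\big)&=D_{k,n}\sum_{l,j'}\bP_{n,j}(\cB,S_{k,n}=l,J_k=j')\,\big|\widehat{hQ_k^{j'}}(-l)\big|^2\\
&\le D_{k,n}\,[\cB]\,\|h\|_2^2 .
\end{align*}
In particular, for $k=0$ and deterministic $g$,
\begin{equation}\label{eq:annealed}
\E|T_j(\cB,g)|^2=D_n\sum_l|\widehat g(-l)|^2\,\bP_{n,j}(\cB,\ S=l).
\end{equation}
\end{lemma}

Since $U_{j,\gamma}(Q)=Q^j(1-\gamma Q)^{a-j}(1-\overline{\gamma Q})^{b+j}$, we have for fixed $j$ and $|\gamma|\le\frac12$
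\begin{equation}\label{eq:taylor}
\begin{gathered}
A_{j,j+1}=-(a-j)\gamma+O(|\gamma|^3),\qquad A_{j,j-1}=-(b+j)\bar\gamma+O(|\gamma|^3),\\
A_{j,j}=1+(a-j)(b+j)|\gamma|^2+O(|\gamma|^4),\qquad|A_{j,j'}|\le C_j\big(\tfrac32|\gamma|\big)^{|j'-j|}.
\end{gathered}
\end{equation}
The event $|\gamma_m|>\frac12$ has exponentially small probability. Define
\[
r_+(j)=\nu|a-j|^2,\qquad r_-(j)=\nu|b+j|^2,\qquad\kappa_j=r_+(j)+r_-(j).
\]
Then $\kappa_0=\frac12(s^2+t^2)$, and for fixed $j$ and $d$,
\begin{equation}\label{eq:rates}
\pi_m(j,j\pm1)=\frac{r_\pm(j)}m+O(m^{-2}),\qquad\sum_{|j'-j|\ge d}\pi_m(j,j')=O(m^{-d}).
\end{equation}

\subsection{Moving the first jump}
Fix $j$ and $R>1$. Let $\cE_R$ be the set of paths from $j$ whose first jump occurs at a step $\sigma\ge n/R$. Let $\cE_R^\pm$ be the subset where this jump goes to $j\pm1$. For $\omega\in\cE_R^\pm$, let $\omega^\#$ be the path which agrees with $\omega$ at times $m\le\sigma$ and equals $j\pm1$ at times $m\geq\sigma$.

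For a path from $j\pm1$, let $\sigma^\#$ be the step of its first jump, with $\sigma^\#=k-1$ if there is none. Define
\begin{equation}\label{eq:Psi}
\Psi^\pm(x)=r_\pm(j)\,u^{\kappa_j-\kappa_{j\pm1}-1}\,\mathbf 1\Big\{u\ge\frac1R,\ \frac{\sigma^\#}n<u<1\Big\},\qquad u=1\pm\Big(x-\frac{S_{k,n}}n\Big).
\end{equation}

\begin{lemma}\label{le:move}
For every set $\cB$ of paths from $j\pm1$,
\[
n\,\bP_{n,j}(\cE_R^\pm,\ \omega^\#\in\cB,\ S_{k,n}=l)=\bE_{n,j\pm1}\big(\Psi^\pm(l/n)+o(1);\ \cB\big),
\]
where $o(1)$ is uniform in $k$, $l$ and the path. Consequently
\begin{equation}\label{eq:bracket}
\big[\cE_R^\pm\cap\{\omega^\#\in\cB\}\big]\le\frac{C_{j,R}}n\,\bP_{n,j\pm1}(\cB).
\end{equation}
Moreover, $[\cE_R\setminus(\cE_R^+\cup\cE_R^-)]=O(n^{-2})$.
\end{lemma}

\begin{proof}
The path $\omega$ is determined by $\omega^\#$ and by $\sigma\in(\sigma^\#,n)$, and
\[
S_{k,n}(\omega)=S_{k,n}(\omega^\#)\mp(n-\sigma).
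\]
So $\omega^\#$ and $l$ determine $\sigma=un$. The probability of $\omega$ is that of $\omega^\#$ multiplied by
\[
\pi_\sigma(j,j\pm1)\prod_{\sigma<m<n}\pi_m(j,j)\Big/\prod_{\sigma\le m<n}\pi_m(j\pm1,j\pm1).
\]
By \eqref{eq:rates}, this equals $n^{-1}(r_\pm(j)u^{\kappa_j-\kappa_{j\pm1}-1}+o(1))$. This gives the formula, and \eqref{eq:bracket} follows because $\omega$ and $\omega^\#$ end in the same state. For a first jump of size two, the same argument applies with a factor $O(n^{-2})$. First jumps of larger size have total probability $O(n^{-2})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:block}}
Let $\Xi=F_n/F_k$. Its conditional mean given $\F_k$ is the constant $\E\Xi=\prod_m\E A_{0,0}(\gamma_m)$. Condition on $\F_k$ and consider the linear map $h\mapsto\int h(\Xi-\E\Xi)$.

From $L^1(d\theta)$ to $L^1(\mathbb P)$ its norm is at most $2\E|\Xi|\le C$. For the $L^2$-norm, expand $\Xi$ into paths from $0$. The paths with a jump form $\cE_2$, and $[\cE_2]\le C/k$ by Lemma \ref{le:move}. The constant path contributes $(\prod_mA_{0,0}(\gamma_m)-\E\Xi)\int h$. By \eqref{eq:taylor}, the first factor has variance at most $C\sum_{m\ge k}m^{-2}$. So the $L^2$-norm of the map is at most $Ck^{-1/2}$.

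By the Riesz--Thorin theorem, its $L^p$-norm is at most $Ck^{1/p-1}$. Take $h=gF_k$ and use \eqref{eq:onepoint}. \qed

\subsection{Large initial states}
The coefficients $B_j$ decay slowly, because $p_n$ vanishes on the circle. We therefore need a local estimate for $S$ which is uniform in $j$. Assume from now on in this section that $\Re\alpha>-\alpha_*$. We can then fix $q\in(1,2)$ with
\[
q\ne1+2\Re\alpha,\qquad\chi:=\nu(q-1-2\Re\alpha)_+<1 .
\]

\begin{lemma}\label{le:moment}
For $0\le m\le n$,
\[
\big(\bE_{n,j}|J_m|^q\big)^{1/q}\le C(1+|j|)\Big(\frac{n+1}{m+1}\Big)^{\chi}.
\]
In particular $\bE_{n,j}|S|^q\le C(1+|j|)^q(n+1)^q$. Also, for fixed $j$,
\begin{equation}\label{eq:bigjump}
\sum_{|j'-j|\ge2}\pi_m(j,j')(1+|j'|)^q\le C_j(m+1)^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
We first show that for $|\zeta|<1$,
\begin{equation}\label{eq:sobolev}
\sum_{j'}|j'|^q|A_{j,j'}(\zeta)|^2\le C(1+|j|)^q\int|U_{j,\zeta}|^2\big(1+|M_\zeta'|^q\big),
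\end{equation}
where the integral is over $|Q|=1$. We have
\[
|U_{j,\zeta}|\asymp|1-\zeta Q|^{\Re\alpha},\qquad|\partial U_{j,\zeta}|\le C(1+|j|)|1-\zeta Q|^{\Re\alpha-1}.
\]
Let $\delta=1-|\zeta|$. Use a smooth partition of unity to split $U_{j,\zeta}$ into pieces on which $|1-\zeta Q|\asymp\rho$, with $\rho$ dyadic and $\delta\lesssim\rho\lesssim1$. By interpolation between $L^2$ and $H^1$, each piece has squared $H^{q/2}$-norm at most $C(1+|j|)^q\rho^{1+2\Re\alpha-q}$. The norms form a geometric series. So the left side of \eqref{eq:sobolev} is at most $C(1+|j|)^q(1+\delta^{1+2\Re\alpha-q})$. The integral on the right is at least a constant times $1+\delta^{1+2\Re\alpha-q}$, since $|M'_\zeta|\asymp1/\delta$ on an arc of length $\delta$ where $|1-\zeta Q|\asymp\delta$. This proves \eqref{eq:sobolev}.

Now fix $z$ and regard $L_n-L_m$ and $Q_n$ as functions of $Q=Q_m$. Composing M\"obius maps gives
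\begin{equation}\label{eq:mobius}
L_n-L_m=\ell+\log(1-\zeta Q),\qquad|\zeta|<1,
\end{equation}
where $\ell$ and $\zeta$ depend only on $z$ and $\gamma_m,\dots,\gamma_{n-1}$. For $|z|=1$, $Q_n$ is a unimodular multiple of $M_\zeta(Q)$. Hence $F_nQ_n^j/F_m$ is a multiple of $U_{j,\zeta}(Q)$. By orthogonality of the paths, the mean square of its $j'$-th coefficient is $D_{m,n}\bP_{n,j}(J_m=j')$. By the chain rule,
\[
|M_\zeta'(Q)|=\prod_{m\le m'<n}\frac{1-|\gamma_{m'}|^2}{|1-\gamma_{m'}Q_{m'}|^2}.
\]
The expectation of the right side of \eqref{eq:sobolev} therefore factorizes. By \eqref{eq:gauss}, used with $N_m+q$ in place of $N_m$,
\[
\E\left(|(1-\gamma_m)^\lambda|^2\Big(\frac{1-|\gamma_m|^2}{|1-\gamma_m|^2}\Big)^q\right)=d_m\Big(1+\frac{\nu q(q-1-2\Re\alpha)}m+O(m^{-2})\Big).
\]
This is finite for every $m\geq0$, because $q<1+2\Re\alpha+1/\nu$. The first claim follows, and the second follows by Minkowski's inequality. For \eqref{eq:bigjump}, use \eqref{eq:taylor} when $|\gamma_m|\le\frac12$ and \eqref{eq:sobolev} otherwise.
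\end{proof}

\begin{lemma}\label{le:uniform}
Let $j\ne0$, and let $\tau$ be the largest $m$ with $jJ_m\le0$. For $|l|\le n/4$ and $1\le R\le n$,
\[
\bP_{n,j}(S=l,\ \tau\le n/R)\le CR^{1-q}/n,
\]
with $C$ independent of $j$. Hence $\bP_{n,j}(S=l)\le C(1+|l|)/(n+1)$ for all $n$, all $l$ and all $j\ne0$.
\end{lemma}

\begin{proof}
Complex conjugation reverses the sign of the chain and replaces $(a,b)$ by $(\bar b,\bar a)$, so we may take $j>0$. If $S=l$ and $|l|\leq n/4$, then $\tau$ exists. There are two cases.

\emph{The jump at step $\tau$ goes from $1$ to $0$.} Let $k$ be a power of two, and consider $\tau=m$ with $k\le m+1<2k$. These values contribute
\[
\sum_{m}\sum_{x\ge n-2k}\bP_{n,j}(\mathcal C_{m,x})\,\pi_m(1,0)\,\bP_{m,0}(S=l-x).
\]
Here $\mathcal C_{m,x}$ is the event that $J_{m+1},\dots,J_n$ are positive, have sum $x$, and $J_{m+1}=1$. For fixed $x$, the events $\mathcal C_{m,x}$ are disjoint, because partial sums of positive integers increase strictly. We have $\pi_m(1,0)\le C/k$. Also
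\[
\bP_{m,0}(S=l-x)\le C\,\bP_{2k,0}(S=l-x),
\]
since the chain stays at $0$ from time $2k$ to time $m$ with probability bounded below. (For small $k$ we use that $\pi_{m'}(0,0)>0$ for every $m'$.) By Lemma \ref{le:moment}, the contribution is at most
\[
\frac Ck\,\bP_{2k,0}(S\le l-n+2k)\le\frac Ck\Big(\frac kn\Big)^q .
\]
The sum over $k\le n/R+1$ is at most $CR^{1-q}/n$.

\emph{The jump at step $\tau$ has size at least two.} The function $M_\gamma$ is analytic in the disc and unimodular on the circle. So multiplication by it does not increase the $L^2$-norm of the part of a function with frequencies at most $r$. Therefore $\pi_m(j,(-\infty,r])$ is nonincreasing in $j$. For the weight $(1+|j'|)^q\mathbf 1\{j'\le0\}$, a jump from any state $\ge2$ is thus dominated by a jump from the state $2$. Moreover, $S=l$ and $\tau=m$ force $\sum_{m'\le m}J_{m'}\le l-n+m$. By \eqref{eq:bigjump} for the states $1$ and $2$, and by the moment bound for $S$, the value $\tau=m$ contributes at most $C(m+1)^{-2}((m+1)/n)^q$. The sum over $m\le n/R$ is again at most $CR^{1-q}/n$.

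For the last claim take $R=1$. The case $|l|>n/4$ is trivial.
\end{proof}

\subsection{Proof of Proposition \ref{prop:last}}
By \eqref{eq:last} and \eqref{eq:annealed},
\[
\E|\widehat{\Delta_n}(l)|^2=D_n\sum_{j\ne0}|B_j|^2\,\bP_{n,j}(S=l).
\]
Since $\Re\alpha>-\frac12$, the sum $\sum|B_j|^2$ is finite. So Lemma \ref{le:uniform} gives \eqref{eq:lastL2}, and with it the case $s\le1$.

Let the given exponents have $s=s_0\in(1,2)$. Write them in the form \eqref{eq:leaf}, now with any angle $\phi$. Let $w$ vary in the rectangle $1\le s\le2$, $|\Im w|\le T$. The quantity $\Re\alpha/s$ is constant there and exceeds $-\alpha_*$. The function $\widehat{\Delta_n}(l)$ is holomorphic in $w$, and $s/2$ is an affine function of $\Re w$. By the duality argument that proves the Riesz--Thorin theorem,
\[
w\mapsto\log\|\widehat{\Delta_n}(l)\|_{L^{2/s}(\mathbb P)}-(s-1)\log n-\tfrac12\log(1+|l|)
\]
is subharmonic. On the side $s=1$ it is bounded above, by \eqref{eq:lastL2}. On the whole rectangle, \eqref{eq:gauss} gives
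\[
\|\widehat{\Delta_n}(l)\|_{2/s}\le2\|f_{n+1}(0)\|_{2/s}\le Cn^{s/2}.
\]
So the function is bounded above on the side $s=2$, and is at most $C+\log n$ on the horizontal sides. The harmonic measure of the horizontal sides is less than $\epsilon$ when $T$ is large. \qed

\section{Proof of the main results}

\subsection{The chaos phase}

\begin{lemma}\label{le:growth}
If $s<2$, then $\E|\int gF_n|\le C_\epsilon\|g\|_\infty n^{\Upsilon(s,t)+\epsilon}$ for every $\epsilon>0$.
\end{lemma}

\begin{proof}
Decompose the martingale $k\mapsto\E(\int gF_n|\F_k)$ into dyadic increments. By \eqref{eq:gauss} and Proposition \ref{prop:block}, the increment at scale $k$ has $L^1$-norm at most $C(n/k)^{(s^2-t^2)/4}k^{\Lambda(s)+\epsilon}$. The initial term is $O(n^{(s^2-t^2)/4})$.
\end{proof}

\begin{lemma}\label{le:mart}
For all $(\alpha,\beta)$ in phase $\mathrm I$, the martingale $W_k=F_k/\E F_k$ converges to $\mu_{\alpha,\beta}$ almost surely and in $L^1(\mathbb P;\cH^{-2})$.
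\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:block} to $g=z^{-l}$ and sum over $l$. Since $\Lambda(s)<\frac14(s^2-t^2)$, we get $\E\|W_{2k}-W_k\|_{\cH^{-2}}\le Ck^{-\delta}$ for some $\delta>0$, locally uniformly in phase I. So $W_k$ converges to some $W_\infty$. By Cauchy's formula, the convergence along $k=2^i$ is almost surely locally uniform in $(\alpha,\beta)$. Thus $W_\infty$ has a holomorphic version, as does $\mu_{\alpha,\beta}$. Phase I is connected, so it is enough to identify $W_\infty$ for small real $(\alpha,\beta)$. For such exponents $b=\bar a$; compare \cite{cn,ln}.

Fix $k\ge1$, $\theta$ and $\rho<1$, and put $\xi=\rho e^{i\theta}$. By \eqref{eq:mobius}, $e^{L_n-L_k}$ at the point $\xi$ is an affine function of $Q_k(\xi)$, with coefficients independent of $\F_k$. It converges to a nonzero limit as $n\to\infty$. Since $Q_k(\xi)$ is not constant, Fubini's theorem shows that the coefficients converge. Therefore
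\[
G(\xi)-L_k(\xi)=\ell+\log(1-\zeta Q_k(\xi)),\qquad|\zeta|\le1,
\]
with $(\ell,\zeta)$ independent of $\F_k$. Rotating all $\gamma_m$ with $m\ge k$ by a common angle rotates $\zeta$ and fixes $\ell$. Let $K_\rho(\theta)=|e^{aG(\xi)}|^2(1-\rho^2)^{\nu|a|^2}$, which has mean one. Then
\begin{align*}
\E(K_\rho(\theta)|\F_k)&=|e^{aL_k(\xi)}|^2\,\psi_\rho(|Q_k(\xi)|),\\
\psi_\rho(x)&=(1-\rho^2)^{\nu|a|^2}\,\E\Big(|e^{a\ell}|^2\sum_{d\ge0}\Big|\binom ad\Big|^2|\zeta x|^{2d}\Big).
\end{align*}
The series is at least one, increasing, and uniformly continuous in $|\zeta x|\in[0,1]$. So $\psi_\rho(x)/\psi_\rho(1)\le1$, and this ratio tends to one as $x\to1$, uniformly in $\rho$.

As $\rho\to1$ we have $|Q_k(\xi)|\to1$ and $|e^{aL_k(\xi)}|^2\to F_k(\theta)$, and the latter variables are bounded in $L^2$. Taking expectations gives $\psi_\rho(1)\to1/\E F_k$. Hence $\E(K_\rho(\theta)|\F_k)\to W_k(\theta)$ in $L^1$. By Lemma \ref{le:gaussian}, $\int gK_\rho\to\mu_{\alpha,\beta}(g)$ weakly in $L^2$. It follows that $\E(\mu_{\alpha,\beta}(g)|\F_k)=\int gW_k$. Letting $k\to\infty$ completes the proof.
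\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(i)]
By \eqref{eq:gauss}, $B_0\ne0$. We have
\[
\frac{f_{n+1}}{\E f_{n+1}(0)}=W_n+\frac{\Delta_n}{B_0\E F_n}.
\]
By Proposition \ref{prop:last}, the expected $\cH^{-2}$-norm of the last term is at most $Cn^{\Lambda(s)+\epsilon-(s^2-t^2)/4}$. This tends to zero, and Lemma \ref{le:mart} applies to $W_n$.
\end{proof}

\subsection{The white noise phase}
We make the assumptions of Theorem \ref{th:main}(ii). They imply $t>1$, $\kappa_0\ge1$, and $\kappa_j>0$ for every $j$.

Let $(\mathsf J_u)_{0<u\le1}$ be the chain which runs downwards from $u=1$ and jumps from $j$ to $j\pm1$ at rate $r_\pm(j)/u$. It does not explode, since its generator maps $1+j^2$ to $O((1+j^2)/u)$. It makes infinitely many jumps. By \eqref{eq:rates}, the states and rescaled jump times of the discrete chain on $[n/K,n]$ converge in law to those of $\mathsf J$ on $[1/K,1]$. By Lemma \ref{le:moment},
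\begin{equation}\label{eq:early}
\bE_{n,j}\sum_{m\le n/K}|J_m|\le C_j\,nK^{\chi-1}\qquad(1\le K\le n).
\end{equation}
Hence $\mathsf S=\int_0^1\mathsf J_u\,du$ exists. Let $u^\#$ be the first jump time of $\mathsf J$. Define $\Psi^\pm$ for this chain by \eqref{eq:Psi}, with $(\mathsf S,u^\#)$ in place of $(S_{k,n}/n,\sigma^\#/n)$, and put
\[
\varrho_{j,R}=\sum_\pm\bE_{j\pm1}\Psi^\pm(0).
\]

Given the sequence of states and all other jump times, the second jump time has a density, and $\mathsf S$ depends on it with slope $\pm1$. So almost surely $(0,\mathsf S,u^\#)$ is not a point of discontinuity of the bounded function $\Psi^\pm$. Take $k=\lfloor n/K\rfloor$, and let first $n\to\infty$, then $K\to\infty$, and then $\epsilon\to0$. In this limit,
\begin{equation}\label{eq:flat}
\sum_\pm\bE_{n,j\pm1}\Psi^\pm(0)\to\varrho_{j,R},\qquad\bE_{n,j\pm1}\sup_{|x|\le\epsilon}|\Psi^\pm(x)-\Psi^\pm(0)|\to0 .
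\end{equation}
The second statement remains true if the power of $u$ in \eqref{eq:Psi} is replaced by any complex power.

We also have $\varrho_{0,2}>0$. Indeed, $r_+(0)$, $r_-(1)$ and $r_-(0)$ are positive. Start the chain at $1$. Let it jump to $0$ near time $\frac12$, jump to $-1$ near time $\frac14$, and then stay there until a small time. By Lemma \ref{le:moment}, with positive probability this happens and $\mathsf S$ is close to $\frac14$. Then $u$ is close to $\frac34$ in \eqref{eq:Psi}, and $\Psi^+(0)>0$.

Fix a trigonometric polynomial $g$, and put $\mathsf M=\mu_{2\Re\alpha,2\Re\beta}(|g|^2)$. Let
\[
Y_j=\sqrt{n/D_n}\int gF_nQ_n^j,
\]
and let $Y_j^R$ be the part of $Y_j$ that comes from the paths in $\cE_R$.

\begin{lemma}\label{le:clt}
Let $Y=\sum_jc_jY_j^R$ be a fixed finite linear combination, and let $v=\sum_j|c_j|^2\varrho_{j,R}$. Put $k=\lfloor n/K\rfloor$. As $n\to\infty$ and then $K\to\infty$, we have in $L^1$
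\[
\E(|Y|^2|\F_k)\to v\mathsf M,\qquad\E(Y^2|\F_k)\to0,\qquad\E(e^{i\Re Y}|\F_k)\to e^{-v\mathsf M/4}.
\]
\end{lemma}

\begin{proof}
Let $K>\max(R,4)$ and $h=gF_k/\sqrt{D_k}$, so that $Y_j^R=\sqrt{n/D_{k,n}}\,T_j(\cE_R,h)$. Apply Lemma \ref{le:mart} to $(2\Re\alpha,2\Re\beta)$ and Lemma \ref{le:growth} to $(2\alpha,2\beta)$. Since $\Upsilon(2s,2t)<s^2$, we obtain
\begin{equation}\label{eq:h}
\|h\|_2^2\to\mathsf M\qquad\text{and}\qquad\int h^2\to0\qquad\text{in }L^1.
\end{equation}
By Lemma \ref{le:exact}, a set $\cB$ of paths contributes at most $Cn[\cB]$ to the second moment. So by Lemma \ref{le:move} we may discard the paths whose first jump has size at least two.

\emph{Step 1: the covariance.} Fix $\epsilon<\frac14$, and let $\Pi$ be the projection onto the frequencies $|l|>\epsilon n$. By \eqref{eq:annealed} at time $k$, the Markov property and \eqref{eq:early}, for fixed $j_1$ and large $n$,
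\begin{equation}\label{eq:high}
\E\,\bE_{n,j_1}\|\Pi(hQ_k^{J_k})\|_2^2\le C\,\bP_{n,j_1}\Big(\Big|\sum_{m\le k}J_m\Big|>\frac{\epsilon n}2\Big)\le\frac{CK^{\chi-1}}\epsilon .
\end{equation}
By Lemmas \ref{le:exact} and \ref{le:move}, the paths with $|S_{k,n}|>\epsilon n$ are therefore negligible as $K\to\infty$. We discard them for this step.

If two paths from $j$ and $\tilde j$ have the same increments, their values of $S_{k,n}$ differ by $(j-\tilde j)(n-k)$. If they have opposite increments, these values add up to $(j+\tilde j)(n-k)$. By \eqref{eq:rot}, the only terms that remain are $\E(|Y_j^R|^2|\F_k)$ and $\E(Y_j^RY_{-j}^R|\F_k)$.

By Lemmas \ref{le:exact} and \ref{le:move}, the first of these is
\[
\sum_\pm\bE_{n,j\pm1}\sum_{|l|\le\epsilon n}\Psi^\pm(l/n)\,\big|\widehat{hQ_k^{J_k}}(-l)\big|^2+o(1)\|h\|_2^2 .
\]
Replace $\Psi^\pm(l/n)$ by $\Psi^\pm(0)$ using \eqref{eq:flat}, and restore the large $l$ using \eqref{eq:high}. Parseval's identity then gives $\varrho_{j,R}\|h\|_2^2$, up to an error which vanishes in $L^1$ in the limit.

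For the second, each path $\omega$ is paired with $-\omega$, and the pair has the complex weight
\[
\mathsf m(\omega)=\E(\cA(\omega)\cA(-\omega))/D_{k,n}.
\]
This is a product over the steps. The computation in Lemma \ref{le:move}, with \eqref{eq:taylor}, gives $n\,\mathsf m(\omega)=(c\,u^{c'}+o(1))\mathsf m(\omega^\#)$ for complex constants $c,c'$. By the Cauchy--Schwarz inequality, $|\mathsf m(\omega^\#)|$ is at most the average of the probabilities of $\omega^\#$ and $-\omega^\#$. So \eqref{eq:flat} and \eqref{eq:high} justify the same two replacements. The sum over $l$ is now
\[
\sum_l\widehat{hQ_k^{j'}}(-l)\,\widehat{hQ_k^{-j'}}(l)=\int h^2 .
\]
With \eqref{eq:h}, this proves the first two claims.

\emph{Step 2: reduction to multilinear forms.} By \eqref{eq:bracket} and the convergence of the chain, we may discard three more sets of paths:
\begin{itemize}
\item those with only one jump, since $\omega^\#$ is then constant, which has small probability for large $K$;
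\item those with a jump of size at least two;
\item those with more than $r_0$ jumps, where $r_0=r_0(K)$ is large.
\end{itemize}
Choose $\delta>0$ with $s^2(1+\delta)<1-\delta$ and $s(1+\delta)<1$. Let
\[
h'=h\,\mathbf 1\{|F_k|^2\le k^{1-\delta}D_k\}.
\]
By \eqref{eq:onepoint} with $p=2+2\delta$, we have $\E\|h-h'\|_2^2\le Ck^{\delta(s^2(1+\delta)-1+\delta)}\to0$. So we may replace $h$ by $h'$.

Fix a sequence of states $j_0,\dots,j_r$ with increments $\pm1$ and $2\le r\le r_0$. Let the jumps occur at the steps $\sigma_1>\dots>\sigma_r$. Put $\xi_m^+=\gamma_m/\|\gamma_m\|_2$ and $\xi_m^-=\overline{\xi_m^+}$. By \eqref{eq:taylor}, the product of the factors $A_{j,j}(\gamma_m)$ between two jumps is close in $L^2$ to $(\sigma_e/\sigma_{e+1})^{\nu(a-j)(b+j)}$. Hence
\[
\frac{\cA(\omega)}{\sqrt{D_{k,n}}}=n^{-r/2}\prod_{e=1}^r\varphi_e(\sigma_e/n)\,\xi_{\sigma_e}^{\pm}+\text{error}.
\]
Here the $\varphi_e$ are bounded functions on $[1/K,1]$, the signs are those of the increments, and the error has second moment $o(n^{-r})$ uniformly. The errors obey the same rotation rule as the amplitudes, so they are orthogonal. There are $O(n^{r-1})$ choices of jump times with a given value of $S_{k,n}$. By Parseval's identity, the errors contribute $o(1)\|h\|_2^2$ to the conditional second moment.

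What is left is a finite sum of multilinear forms in the $\xi_m^\pm$, with $\F_k$-measurable kernels
\[
\mathsf K(\sigma_1,\dots,\sigma_r)=n^{\frac{1-r}2}\,\mathbf 1\{\sigma_1>\dots>\sigma_r\}\prod_e\varphi_e(\sigma_e/n)\int h'Q_k^{j_r}z^{l_0\pm\sigma_1\pm\dots\pm\sigma_r}.
\]
The integer $l_0$ does not depend on the $\sigma_e$, and we have absorbed the condition $\sigma_1\geq n/R$ into $\varphi_1$. The $\ell^2$-norm of $\mathsf K$ is at most $C\|h\|_2$.

\emph{Step 3: Gaussianity.} Split the indices into two nonempty groups, of sizes $r_1$ and $r_2$, and view $\mathsf K$ as a matrix. Write each $\mathbf 1\{\sigma_e>\sigma_{e+1}\}$ as a Fourier integral against a Dirichlet kernel. This separates the variables, at the cost of a factor $(C\log n)^r$. Pairing with two unit vectors then gives an expression
\[
n^{\frac{1-r}2}\int h'Q_k^{j_r}z^{l_0}P_1P_2,
\]
where $P_1,P_2$ are trigonometric polynomials. Each frequency in $P_i$ arises from $O(n^{r_i-1})$ index tuples, so $\|P_i\|_2^2\le Cn^{r_i-1}$. The operator norm is thus at most
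\[
C(\log n)^r\,n^{-1/2}\|h'\|_\infty\le C(\log n)^rn^{-\delta/2}\to0 .
\]
Apply Theorem \ref{th:fourth} conditionally on $\F_k$. Since $(\Re Y)^2=\frac12|Y|^2+\frac12\Re Y^2$, the third claim follows from the first two.
\end{proof}

Every fixed $\F_{k_1}$ is eventually contained in $\F_k$. So the lemma gives convergence jointly with the whole sequence $(\gamma_m)$, and in particular with $G$.

\begin{proof}[Proof of Theorem \ref{th:main}(ii) when $s^2+t^2>2$]
Now $\kappa_0>1$. For $j\ne0$, Lemma \ref{le:uniform} and \eqref{eq:annealed} give, for large $n$,
\[
\E|Y_j|^2\le C,\qquad\E|Y_j-Y_j^R|^2\le CR^{1-q}.
\]
For $j=0$, the first jump occurs at step $m$ with probability at most $C(m+1)^{\kappa_0-1}n^{-\kappa_0}$. There is no jump with probability $O(n^{-\kappa_0})$. Applying Lemma \ref{le:uniform} after the first jump gives, for $1\le R\le n$,
\[
\bP_{n,0}(S=l,\text{ no jump at a step}\ge n/R)\le C(1+|l|)R^{1-\kappa_0}/n .
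\]
So $\E|Y_0|^2\le C$ and $\E|Y_0-Y_0^R|^2\le CR^{1-\kappa_0}$.

By \eqref{eq:last}, $\sqrt{n/D_n}\int gf_{n+1}=\sum_jB_j\eta^jY_j$, and the terms are orthogonal. Up to a small $L^2$-error we may truncate the sum and replace $Y_j$ by $Y_j^R$. Then we condition on $\eta$ and apply Lemma \ref{le:clt}. Let
\[
\varrho=\sum_j|B_j|^2\lim_{R\to\infty}\varrho_{j,R}.
\]
It is finite by the bounds above, and positive because $B_0\ne0$ and $\varrho_{0,R}\geq\varrho_{0,2}>0$. We conclude that $\sqrt{n/D_n}\int gf_{n+1}$ converges to $\sqrt\varrho\,\mathcal W(g)$, together with its second moment. Taking $g=1$ gives $V_{n+1}\sim\varrho D_n/n\sim cn^{s^2-1}$.

By linearity in $g$, all finite-dimensional distributions converge. The same bounds give
\begin{equation}\label{eq:tight}
\E|\widehat{f_n}(l)|^2\le C(1+|l|)V_n .
\end{equation}
So $f_n/\sqrt{V_n}$ is bounded in $L^2(\mathbb P;\cH^{-3/2})$, and hence tight in $\cH^{-2}$.
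\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(ii) when $s^2+t^2=2$]
Now $D_n/(n|\E F_n|^2)$ has a positive limit. By Proposition \ref{prop:block} with $p=2$, the dyadic increments
\[
X_i=\int g(W_{2^i}-W_{2^{i-1}})
\]
are bounded in $L^2$ for large $i$, so that $\E|\int gW_n|^2=O(\log n)$. By the proof of that proposition, the constant path contributes $o(1)$ to $X_i$ in $L^2$. The rest of $X_i$ is $Y_0^2$, that is $Y_0^R$ with $R=2$, at time $n=2^i$, times a deterministic factor whose modulus has a positive limit. Lemma \ref{le:clt} therefore applies to $X_i$, with some $v>0$.

In particular $X_i$ converges in law together with its second moment. So the variables $|X_i|^2$ are uniformly integrable for large $i$. If $K$ is a power of two, the differences
\[
(\Re X_i)^2-\E\big((\Re X_i)^2\,\big|\,\F_{2^i/K}\big)
\]
form a finite sum of uniformly integrable martingale difference sequences. Their averages tend to zero in $L^1$. Letting $K\to\infty$, we obtain
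\[
\frac1I\sum_{i\le I}(\Re X_i)^2\to\frac{v\mathsf M}2\quad\text{in }L^1,\qquad\frac1I\,\E\max_{i\le I}|X_i|^2\to0 .
\]
These are the hypotheses of the stable martingale central limit theorem \cite[Theorem 3.2]{hh}. Applying it also to complex multiples of $g$ gives $I^{-1/2}\sum_{i\le I}X_i\to\sqrt v\,\mathcal W(g)$, jointly with $G$.

An incomplete dyadic block is $O(1)$ in $L^2$. So is $\int g\Delta_n/\E F_n$, by \eqref{eq:lastL2}. The phase of $\E f_n(0)$ does not matter, by circular symmetry. This proves convergence of the finite-dimensional distributions, and also $V_n\sim v|\E f_n(0)|^2\log_2n$. The bound \eqref{eq:tight} follows from the same estimates.
\end{proof}

\subsection{The free energy}
We prove Theorem \ref{th:free}. Put $u_n(w)=\log|\mathcal Z_n(w)|/\log n$. Below, ``with high probability'' means with probability tending to one.

\emph{Step 1: for every $w$ and $\epsilon>0$, $u_n(w)\le\Upsilon+\epsilon$ with high probability.} For $s<2$ this follows from Lemma \ref{le:growth} and Proposition \ref{prop:last}. For $s\ge2$, let
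\[
X=\cos\phi\,\log|p_n|+\sin\phi\,\Im\log p_n,\qquad w_c=2/\sqrt\nu,
\]
so that $|f_n|=e^{X\Re w}$. By \eqref{eq:gauss}, $\int e^{w_cX}\le n^{1+\epsilon}$ with high probability. We claim that $w_c\max X\le(2+3\epsilon)\log n$ with high probability. Granting this,
\[
\int|f_n|\le e^{(\Re w-w_c)\max X}\int e^{w_cX}\le n^{s-1+O(\epsilon)} .
\]

To prove the claim, let $X(\theta_0)\ge0$. The function $\Im\log p_n$ grows at rate $n/2$ and has only downward jumps. So on an interval $\mathcal I$ of length $n^{-1-\epsilon}$, on a suitable side of $\theta_0$, the term $\sin\phi\,\Im\log p_n$ is at least its value at $\theta_0$ minus one. This proves the claim when $\cos\phi=0$. In particular $\max|\Im\log p_n|\le C\log n$ with high probability. Also $\max|p_n|^2\le(n+1)\int|p_n|^2\le n^C$ with high probability.

If $\cos\phi>0$, it follows that $|p_n(\theta_0)|\ge n^{-C}$. By Bernstein's inequality, $p_n$ differs on $\mathcal I$ by $o(n^{-C})$ from a Taylor polynomial of bounded degree. Hence $|p_n|\ge c|p_n(\theta_0)|$ on a fixed proportion of $\mathcal I$. Thus $\int e^{w_cX}\ge cn^{-1-\epsilon}e^{w_cX(\theta_0)}$, which proves the claim.

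\emph{Step 2: phases I and III.} At every $w$ in these phases, apart from a discrete set of excluded exponents, $u_n(w)\to\Upsilon$ in probability. This follows from Theorem \ref{th:main} with the test function $1$, because the limits are almost surely nonzero by Lemma \ref{le:gaussian}.

\emph{Step 3: phase II.} The function $\int|f_n|$ is a log-convex function of $\Re w$, and its mean grows polynomially in $n$. So every subsequence has a further subsequence along which, almost surely, the following hold:
\begin{itemize}
\item the subharmonic functions $u_n$ are locally uniformly bounded above;
\item $\limsup u_n\le\Upsilon$ almost everywhere;
\item $u_n\to\Upsilon$ almost everywhere in phases I and III.
\end{itemize}
Such a sequence is relatively compact in $L^1_{\rm loc}$, and its limit points are subharmonic \cite[Theorem 4.1.9]{hormander}. Let $u$ be a limit point. As $\Upsilon$ is continuous, $u\le\Upsilon$ everywhere and $u=\Upsilon$ in phases I and III.

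The function $\tilde u=u-(s-1)$ is subharmonic, because $s$ is harmonic in $w$. It is nonpositive in phase II, which is a connected subset of the half-plane. Suppose it is not identically zero there. Take a point $w_0$ with $s=1$ and $t>1$. By the maximum principle and Hopf's lemma, $\tilde u\le-c(s-1)$ near $w_0$ on the side $s>1$. On the side $s<1$ we are in phase III, so $\tilde u=\frac12(s-1)^2$. The mean of $\tilde u$ over a small disc around $w_0$ is then negative. But $\tilde u(w_0)\ge0$ by upper semicontinuity, which contradicts the sub-mean value inequality.

Hence $u=\Upsilon$ almost everywhere, and Theorem \ref{th:free} follows. The corollary follows because the counting measure of the zeros is $\frac1{2\pi}$ times the Laplacian of $\log|\mathcal Z_n|$. \qed

\section{Discussion and open problems}

We have found that the discreteness of the spectrum changes neither the phase boundaries nor the form of the limits in phases I and III. It enters through the constant $\varrho$ and through the exceptional exponents. Several questions remain.

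\subsection{The glassy phase and its boundary}
In phase II we have an upper bound at each exponent, but a matching lower bound only in $L^1_{\rm loc}$. By analogy with the Gaussian picture in \cite{lrv}, we expect $f_n/(n^{s-1}(\log n)^{-3s/4})$ to converge, for non-exceptional exponents with $t>0$, to an isotropic stable noise of index $2/s$ controlled by the critical chaos. A proof would presumably need a version of the extremal process of \cite{pz} that records the argument of $p_n$. The boundary of phase II is not covered by Theorem \ref{th:main} either.

\subsection{Negative powers}
The function $f_n$ is integrable for all $\Re\alpha>-1$. We used the stronger condition $\Re\alpha>-\alpha_*$ to control the zeros on the circle; Lemma \ref{le:mart} does not need it. It would be interesting to know whether clusters of close eigenvalues create further phases for negative $\Re\alpha$ and small Dyson index.

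\subsection{Other models}
The chain relies on the rotation invariance of the Verblunsky coefficients. The argument in Step 3 of the last proof is general: for any model, convergence in the white noise phase together with an upper bound determines the glassy free energy. One can ask whether the zeros of $w\mapsto\int_T^{T+1}|\zeta(\frac12+ix)|^w\,dx$, for typical large $T$, follow the law found here for the CUE.

\section*{Appendix: Complex chaos, Sobolev spaces, and a central limit theorem}

The space $\cH^{-r}$ consists of the formal Fourier series $h$ with $\sum_l(1+l^2)^{-r}|\widehat h(l)|^2<\infty$. For such $h$ and smooth $g$ we write $h(g)=\int gh$. Let $G_k$ be the sum of the first $k$ terms of $G$, restricted to the circle. Put
\[
\mu^{(k)}_{\alpha,\beta}=\exp\Big(aG_k+b\bar G_k-\nu ab\sum_{m\le k}\frac1m\Big).
\]
For real exponents this is the martingale that defines GMC in \cite{webb}. For complex exponents, the real and imaginary parts of the exponent are correlated, so we include the construction.

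\begin{lemma}\label{le:gaussian}
In phase $\mathrm I$, the martingale $\mu^{(k)}_{\alpha,\beta}$ converges almost surely and in $L^1(\mathbb P;\cH^{-2})$. The limit $\mu_{\alpha,\beta}$ has a version which is holomorphic in $(\alpha,\beta)$. For fixed exponents, $\mu_{\alpha,\beta}(1)\ne0$ almost surely. For small real exponents and smooth $g$, the functions $K_\rho$ from the proof of Lemma \ref{le:mart} satisfy $\int gK_\rho\to\mu_{\alpha,\beta}(g)$ weakly in $L^2$.
\end{lemma}

\begin{proof}
The field $\mu^{(2k)}/\mu^{(k)}-1$ is stationary and independent of $\mu^{(k)}$. Its covariance function is
\[
\exp\Big(\nu\sum_{k<m\le2k}\frac{|a|^2z^m+|b|^2z^{-m}}m\Big)-1 .
\]
The Fourier coefficients of the exponent have bounded sum and are $O(1/k)$. So the Fourier coefficients of the covariance are $O(1/k)$ as well. Interpolating as in the proof of Proposition \ref{prop:block}, we get $\E\|\mu^{(2k)}-\mu^{(k)}\|_{\cH^{-2}}\le Ck^{-\delta}$ locally uniformly in phase I. This gives convergence and holomorphy.

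For each $k$, the limit is the product of $\mu^{(k)}$ and a generalized function that depends only on $(Z_m)_{m>k}$. Given these variables, $\mu_{\alpha,\beta}(1)$ is real analytic in $Z_1,\dots,Z_k$. So it vanishes identically or is almost surely nonzero. Thus $\{\mu_{\alpha,\beta}(1)=0\}$ is a tail event, up to a null set. It has probability zero because $\E\mu_{\alpha,\beta}(1)=1$.

Finally, for small real exponents, $\int gK_\rho$ is bounded in $L^2$. Its conditional expectation given $Z_1,\dots,Z_k$ converges to $\int g\mu^{(k)}$ as $\rho\to1$. This proves the last claim.
\end{proof}

In Section 4.2 we used the following combination of two known results.

\begin{theorem}[Mossel, O'Donnell and Oleszkiewicz; Nualart and Peccati; Peccati and Tudor]\label{th:fourth}
Let $\xi_m^+$ be independent rotation invariant complex random variables with $\E|\xi_m^+|^2=1$ and bounded fourth moments, and let $\xi_m^-=\overline{\xi_m^+}$. Let $P_n$ be the real part of a sum of boundedly many forms
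\[
\sum\mathsf K_n(\sigma_1,\dots,\sigma_r)\,\xi^\pm_{\sigma_1}\cdots\xi^\pm_{\sigma_r},\qquad2\le r\le r_0,
\]
whose kernels vanish on the diagonals and are bounded in $\ell^2$. Suppose that for every splitting of the indices into two nonempty groups, the operator norm of the resulting matrix tends to zero. Then $\E e^{iP_n}-e^{-\E P_n^2/2}\to0$.
\end{theorem}

Indeed, the influence of each variable is at most a constant times the square of the largest of these operator norms. By the invariance principle \cite[Theorem 3.18]{moo}, the $\xi_m^+$ may therefore be replaced by Gaussians. The norm of a contraction is at most an operator norm times an $\ell^2$-norm. The conclusion then follows from \cite[Theorems 5.2.7 and 6.2.3]{np}.

\end{document}
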